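\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{nnthm}{Theorem}
\newtheorem{nncorol}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{nnexmp}{Example}
\newtheorem{nnrema}{Remark}
\newtheorem{quest}{Question}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}

\title[Compact Hyperbolic Manifolds]{Holomorphic Discs in Compact Hyperbolic
Manifolds and Ampleness of the Canonical Bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study holomorphic families of discs in compact complex manifolds without
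entire curves. We prove that every such manifold is projective and has ample
canonical bundle. No K\"ahler or other special metric is assumed. This settles
Kobayashi's conjecture for all compact complex manifolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction.}

\subsection{Hyperbolic manifolds and their canonical bundles}

Let $X$ be a compact connected complex manifold of dimension $n\ge 2$, and let
$\Delta$ be the unit disc. Fix a Hermitian metric
$\omega=i\sum\omega_{j\bar k}\,dz_j\wedge d\bar z_k$ on $X$, write
$|v|^2_\omega=\sum\omega_{j\bar k}v_j\bar v_k$, and set
\begin{equation}\label{kappa}
\kappa=\sup\big\{|f'(0)|^2_\omega\;:\;f:\Delta\to X\text{ holomorphic}\big\}.
\end{equation}
By Brody's theorem \cite{Br} the following conditions are equivalent:
\begin{itemize}
\item $X$ is hyperbolic in the sense of Kobayashi;
\item every holomorphic map $\cc\to X$ is constant;
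\item $\kappa<\infty$.
\end{itemize}

A conjecture going back to Kobayashi \cite{Ko} predicts that a compact
hyperbolic manifold is projective and that its canonical bundle $K_X$ is ample;
see also \cite{Ln}. For K\"ahler metrics of negative holomorphic sectional
curvature this was proved by Wu and Yau \cite{WY} in the projective case and by
Tosatti and Yang \cite{TY} in general. Diverio and Trapani \cite{DT} allowed
quasi-negative curvature. The strongest result known to us is in the recent
preprint of OpenAI \cite{OA}: the conjecture holds for every compact hyperbolic
\emph{K\"ahler} manifold.

Much less was known without the K\"ahler assumption. Surfaces can be approached
through their classification. In higher dimensions the conjecture was open, to
our knowledge, even for Hermitian metrics of negative holomorphic sectional
curvature; see Yang and Zheng \cite{YZ}. Lee and Streets \cite{LS} obtained
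ampleness under a stronger curvature condition, assuming also that $X$ carries
a pluriclosed metric. Our main result needs none of these hypotheses.

\begin{nnthm}\label{main}
Let $X$ be a compact connected hyperbolic complex manifold. Then $X$ is
projective and $K_X$ is ample. Moreover, for every Hermitian metric $\omega$,
\begin{equation}\label{volume}
c_1(K_X)^n\ \ge\ \Big(\frac{n}{2\pi\kappa}\Big)^n\int_X\omega^n .
\end{equation}
\end{nnthm}

\begin{nncorol}\label{entire}
Every compact connected complex manifold which is not projective contains a
non-constant entire curve. In particular this holds for every non-K\"ahler one.
\end{nncorol}

\begin{nncorol}\label{hsc}
If a compact connected complex manifold carries a Hermitian metric whose Chern
connection has negative holomorphic sectional curvature, then it is projective,
has ample canonical bundle and carries a K\"ahler--Einstein metric.
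\end{nncorol}

\subsection{Degrees and currents}

Let $\Theta=\ddb\log\det(\omega_{j\bar k})$. This is the curvature form of
$K_X$, and it represents $2\pi c_1(K_X)$. We call a Hermitian metric $\gamma$
\emph{normalized} if $\gamma^n=\omega^n$. For a real $(1,1)$-form $\alpha$ put
$\tr_\gamma\alpha=n\,\alpha\wedge\gamma^{n-1}/\gamma^n$. The heart of the paper
is the following estimate.

\begin{nnthm}\label{degree}
Let $X$ be hyperbolic and let $\gamma$ be a normalized Hermitian metric. Suppose
that a smooth real function $u$ and a constant $c$ satisfy
\begin{equation}\label{poisson}
\tr_\gamma(\Theta+\ddb u)=c .
\end{equation}
Then $c\ge n^2/\kappa$.
\end{nnthm}

Equation \eqref{poisson} has a solution $(u,c)$ for every $\gamma$. Up to a
positive factor, $c$ is the degree of $K_X$ with respect to the Gauduchon metric
conformal to $\gamma$. Since the bound does not depend on $\gamma$, duality turns
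it into an existence statement. We write $T_{ac}$ for the absolutely continuous
part of a positive current $T$.

\begin{nnthm}\label{current}
If $X$ is hyperbolic, then there is a closed positive current
$T=\Theta+\ddb\varphi$ such that $T_{ac}^n\ge (n/\kappa)^n\,\omega^n$ almost
everywhere.
\end{nnthm}

\begin{nnexmp}\label{ball}
Let $X$ be a compact quotient of the unit ball in $\cc^n$, with
$\omega=-\ddb\log(1-|z|^2)$. Then $\kappa=1$ and $\Theta=(n+1)\omega$. So the
factor $n/\kappa$ in Theorems \ref{main} and \ref{current} cannot be replaced by
anything larger than $(n+1)/\kappa$.
\end{nnexmp}

\subsection{Area functions and boundary terms}

Our starting point is the method of Ivashkovich \cite{Iv}. He measures the discs
of a holomorphic family with a $dd^c$-closed form. The Laplacian of the resulting
area function then depends only on what happens near the boundaries of the discs
\cite[\S2.5]{Iv}. If the form is positive on the discs, the area can blow up only
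over a polar set, and elsewhere the family can be continued. Whether such a
\emph{taming} form exists is decided by the Hahn--Banach theorem
\cite[Proposition 3]{Iv}. We adapt this scheme as follows.

\smallskip\noindent (a) We measure discs with the curvature form
$\Theta+\ddb u$, weighted by the Green function. The Laplacian of this area is
again a boundary integral. For variations which fix the center and are
$\gamma$-orthonormal along the boundary, it is exactly $c$.

\smallskip\noindent (b) The same area controls the size of these variations at
the center. If $c$ were small, then continuing the family far enough would
produce a disc with $|f'(0)|^2_\omega>\kappa$.

\smallskip\noindent (c) No taming form is available to prevent a blow-up on the
way. We keep the principle that the boundary should govern the disc, and use the
\emph{energy of the boundary loop} in place of the area. Hyperbolicity implies
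that the Laplacian of this energy is at most linear in the energy, however large
the variations are inside the disc. This is the step that makes a special metric
unnecessary.

\subsection{The structure of the paper, notes}

\noindent 1. Section 2 contains the boundary estimates, of which Lemma \ref{key}
is the main one. In Section 3 we compute the Laplacians and prove Theorem
\ref{degree} by a maximum principle on the space of discs. Section 4 contains the
duality argument and the proofs of the remaining statements. Section 5 gives an
example and open questions.

\smallskip\noindent 2. Several other ideas come from earlier work.
\begin{itemize}
\item Deforming a curve with a fixed point is modelled on Mori's bend and break
\cite{Mo}, and the use of disc functionals on Poletsky's theory \cite{Pl}.
\item Frames that are unitary on the boundary come from Wiener and Masani
\cite{WM}, Lempert \cite{Le} and Donaldson \cite{Do}.
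\item Lemma \ref{balayage} is an $L^2$ relative of Duval's linear isoperimetric
inequality \cite{Du}.
\item Section 4 combines Lamari's duality \cite{La} with Gaveau's description of
the Monge--Amp\`ere operator as an infimum of Laplacians \cite{Gv}.
\end{itemize}

\smallskip\noindent 3. We do not use \cite{OA}. We have seen only the statement
of its result, so we make no claim that our tools differ from those used there in
the K\"ahler case.

\section{Discs in Hyperbolic Manifolds and Their Boundaries.}

\subsection{Notations}

In Sections 2 and 3 the manifold $X$ is hyperbolic and the data $\gamma,u,c$ of
Theorem \ref{degree} are fixed. Constants $C,C_0,C_1,\dots$ may depend on these
data but never on a disc. Norms without a subscript are taken with respect to
$\gamma$, and $\nabla$ is the Chern connection of $\gamma$.

We write $dA$ for the Lebesgue measure and $d\sigma$ for the rotation invariant
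probability measure on $\partial\Delta$. The norm of $L^2(d\sigma)$ is
$\|\cdot\|_2$. The Poisson kernel is $P(z,\zeta)=(1-|z|^2)/|\zeta-z|^2$, and
$P[\psi]$ is the Poisson integral of $\psi|_{\partial\Delta}$.

\begin{defi}
A \emph{disc} is a holomorphic map $f$ from a neighborhood of $\bar\Delta$ to
$X$. We set $\lambda_f=|f'|$ and call
\[
E(f)=\int_{\partial\Delta}\lambda_f^2\,d\sigma
\]
the \emph{boundary energy} of $f$.
\end{defi}

Composing with automorphisms of $\Delta$ and using $\kappa<\infty$, we get
\begin{equation}\label{schwarz}
\lambda_f(z)\le \frac{C_0}{1-|z|^2},\qquad z\in\Delta .
\end{equation}

The curvature of $\gamma$ is bounded. Hence there is $C_1>0$ such that
$4\partial_z\partial_{\bar z}\log|s|^2\ge -C_1\lambda_f^2$ for every holomorphic
section $s\not\equiv0$ of $f^*T_X$ or of its dual. Let $U_f\ge0$ be the solution
of
\[
4\partial_z\partial_{\bar z}U_f=-C_1\lambda_f^2,\qquad U_f|_{\partial\Delta}=0 .
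\]
It is smooth on $\bar\Delta$, and for every $s$ as above
\begin{equation}\label{subh}
\log|s|^2-U_f\quad\text{is subharmonic.}
\end{equation}
Let $b_f=-\partial_rU_f|_{\partial\Delta}$. If $\phi$ is an automorphism of
$\Delta$, Green's formula gives
\begin{equation}\label{green}
\begin{split}
U_f(\phi(0))&=\frac{C_1}{2\pi}\int_\Delta\log\frac1{|w|}\,
\lambda_{f\circ\phi}^2(w)\,dA(w),\\
b_f(\zeta)&=\frac{C_1}{2\pi}\int_\Delta P(z,\zeta)\,\lambda_f^2(z)\,dA(z).
\end{split}
\end{equation}

\subsection{Key lemma}

For discs in $\cc^n$ the function $|f'|$ is subharmonic. In a hyperbolic manifold
the resulting majorization survives up to a constant factor.

\begin{lem}\label{key}
There is a constant $C$ such that $\lambda_f\le C\,P[\lambda_f]$ on $\Delta$ for
every disc $f$.
\end{lem}

\begin{proof}
We may assume that $f$ is not constant. Fix $\eta>0$ and put
$p=P[\lambda_f]+\eta$. This function is positive and continuous on $\bar\Delta$.
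Let $R$ be the maximum of $\lambda_f/p$ on $\bar\Delta$. It is enough to bound
$R$ independently of $f$ and $\eta$. Suppose $R>1$. Then the maximum is attained
at an interior point $z_0$.

\smallskip\noindent\emph{Step 1. Reduction to a bound for $U_f(z_0)$.}
Apply \eqref{subh} to $s=f'$, and then use the concavity of the logarithm:
\[
\log\lambda_f^2(z_0)-U_f(z_0)\le P[\log p^2](z_0)\le\log p^2(z_0).
\]
Therefore $R^2\le e^{U_f(z_0)}$.

\smallskip\noindent\emph{Step 2. The bound.}
Let $\phi(w)=(w+z_0)/(1+\bar z_0w)$ and $\tilde\lambda=\lambda_{f\circ\phi}$.
Since $\lambda_f\le Rp$, we have
\[
\tilde\lambda(w)\le\frac{v(w)}{|1+\bar z_0w|^2},\qquad\text{where }\
v=R\,(1-|z_0|^2)\;p\circ\phi .
\]
The function $v$ is positive and harmonic. By the choice of $z_0$ and by
\eqref{schwarz},
\[
v(0)=(1-|z_0|^2)\lambda_f(z_0)\le C_0 .
\]
Inequality \eqref{schwarz} also applies to $f\circ\phi$. We use it for the factor
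$\tilde\lambda^{7/4}$, and use the bound above for the factor
$\tilde\lambda^{1/4}$:
\[
\tilde\lambda^2(w)\le\Big(\frac{C_0}{1-|w|^2}\Big)^{7/4}
v(w)^{1/4}\,|1+\bar z_0w|^{-1/2}.
\]
By H\"older's inequality, the mean of $v^{1/4}|1+\bar z_0w|^{-1/2}$ over
$|w|=r$ is at most
\[
v(0)^{1/4}\Big(\int_{\partial\Delta}|1+r\bar z_0\zeta|^{-2/3}
d\sigma(\zeta)\Big)^{3/4}.
\]
This is bounded uniformly in $r$ and $z_0$, because $2/3<1$. Now \eqref{green}
gives
\[
U_f(z_0)\le C\int_0^1\log\frac1r\;(1-r^2)^{-7/4}\,r\,dr ,
\]
and this integral converges.
\end{proof}

\begin{lem}\label{balayage}
Every disc $f$ satisfies:

\smallskip i) $\lambda_f(z)\le C\,E(f)^{1/2}(1-|z|)^{-1/2}$ on $\Delta$;

\smallskip ii) $\displaystyle\int_\Delta\log\frac1{|z|}\,\lambda_f^2\,dA\le
C\,E(f)^{1/2}$;

\smallskip iii) $\|b_f\|_2^2\le C\,E(f)$.
\end{lem}

\begin{proof}
i) Use Lemma \ref{key}, the Cauchy--Schwarz inequality and the estimate
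$\|P(z,\cdot)\|_2^2\le2/(1-|z|)$.

ii) By \eqref{schwarz} and Lemma \ref{key},
$\lambda_f^2\le C(1-|z|^2)^{-1}P[\lambda_f]$. The mean of $P[\lambda_f]$ over any
circle $|z|=r$ is at most $E(f)^{1/2}$. It remains to integrate in $r$.

iii) For $0\le\psi\in L^2(d\sigma)$ let
$\psi^*(\zeta)=\sup_{r<1}P[\psi](r\zeta)$. The Hardy--Littlewood maximal theorem
gives $\|\psi^*\|_2\le C\|\psi\|_2$. Put
$\Lambda(\zeta)=\sup_{r<1}\lambda_f(r\zeta)$. By Lemma \ref{key} and the maximal
theorem, $\|\Lambda\|_2\le CE(f)^{1/2}$. By \eqref{schwarz},
\[
\int_0^1\lambda_f^2(r\zeta)\,dr\le\int_0^\infty
\min\Big\{\Lambda(\zeta)^2,\frac{C_0^2}{y^2}\Big\}\,dy=2C_0\Lambda(\zeta).
\]
Together with \eqref{green} this yields
\[
\int_{\partial\Delta}b_f\psi\,d\sigma
=\frac{C_1}{2\pi}\int_\Delta P[\psi]\,\lambda_f^2\,dA
\le C\int_{\partial\Delta}\psi^*\Lambda\,d\sigma
\le C\,\|\psi\|_2\,E(f)^{1/2}.
\]
Take $\psi=b_f$.
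\end{proof}

\subsection{Frames which are unitary on the boundary}

We use the classical factorization theorem \cite{WM,Le,Do}. It says that a smooth
positive definite Hermitian matrix function on $\partial\Delta$ equals $A^*A$,
where $A:\bar\Delta\to GL_n(\cc)$ is smooth and is holomorphic in $\Delta$.

Apply it to the Gram matrix of a holomorphic frame of $f^*T_X$ over a
neighborhood of $\bar\Delta$. We obtain a frame $B=(B_1,\dots,B_n)$ of $f^*T_X$
which is smooth on $\bar\Delta$, holomorphic in $\Delta$ and
$\gamma$-orthonormal on $\partial\Delta$. We call $B$ an \emph{adapted frame}.
It may be very large inside the disc. Nevertheless its derivative on the boundary
is under control.

\begin{lem}\label{frame}
An adapted frame satisfies $|\nabla_zB_j|\le b_f/2$ on $\partial\Delta$.
Consequently $\|\nabla_zB_j\|_2^2\le CE(f)$.
\end{lem}

\begin{proof}
Define the Hermitian matrix $H$ by $|B\xi|^2=\xi^*H\xi$ for $\xi\in\cc^n$. Then
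$H=I$ on $\partial\Delta$. Apply \eqref{subh} and the maximum principle to the
sections $B\xi$. This gives $H\le e^{U_f}I$. The dual frame gives
$H^{-1}\le e^{U_f}I$ in the same way. Thus
\[
e^{-U_f}I\le H\le e^{U_f}I\quad\text{on }\bar\Delta,
\]
with equality on $\partial\Delta$. Hence $|\xi^*(\partial_rH)\xi|\le b_f|\xi|^2$
on $\partial\Delta$, so the operator norm of $\partial_rH$ is at most $b_f$
there.

The tangential derivative of $H$ vanishes on $\partial\Delta$, so
$\partial_zH=\frac{\bar z}2\,\partial_rH$ there. Since
$\nabla_zB=B\,H^{-1}\partial_zH$, the first claim follows. The second follows
from Lemma \ref{balayage} iii).
\end{proof}

\section{The Area Function and Its Laplacian.}

\subsection{Functionals on the space of discs}

Put $\Theta_u=\Theta+\ddb u$. Let $x_0$ be a point where $u$ attains its
\emph{minimum}. From now on all discs are centered at this point: $f(0)=x_0$.
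Besides $E$ we consider the functionals
\[
J(f)=|f'(0)|_\omega^2,\qquad
N(f)=\frac1\pi\int_\Delta\log\frac1{|z|}\;f^*\Theta_u .
\]
By \eqref{kappa} and Lemma \ref{balayage} ii),
\begin{equation}\label{bounds}
J(f)\le\kappa,\qquad |N(f)|\le C\,E(f)^{1/2}.
\end{equation}
If $f^*\Theta_u=\ddb\psi$, then Jensen's formula reads
\begin{equation}\label{jensen}
N(f)=\int_{\partial\Delta}\psi\,d\sigma-\psi(0).
\end{equation}

\begin{lem}\label{center}
An adapted frame satisfies $\sum_j|B_j(0)|_\omega^2\ge n\,e^{-N(f)/n}$.
\end{lem}

\begin{proof}
Let $d=|B_1\wedge\dots\wedge B_n|^2_\omega$. Since $\gamma$ is normalized, $d=1$
on $\partial\Delta$. Formula \eqref{jensen} applies to $\psi=\log d+u\circ f$.
By the choice of $x_0$,
\[
N(f)=\int_{\partial\Delta}u\circ f\,d\sigma-u(x_0)-\log d(0)\ge-\log d(0).
\]
Now apply the inequality of arithmetic and geometric means to the eigenvalues of
the $\omega$-Gram matrix of $B(0)$, whose determinant is $d(0)$.
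\end{proof}

\subsection{Tubes}

\begin{defi}
A \emph{tube} is a holomorphic map $\Psi:W\to X$, with $W\subset\cc\times\cc^n$
open, such that $(z,w)\mapsto(z,\Psi(z,w))$ is a biholomorphism onto an open
subset of $\cc\times X$. A map $f:\bar\Delta\to X$ \emph{lies in} the tube if its
graph is contained in that open subset.
\end{defi}

In this case $f(z)=\Psi(z,g(z))$ for a unique $g:\bar\Delta\to\cc^n$. We need the
following special case of a theorem of Forstneri\v c \cite[Theorem 1.2]{Fo}. The
vector bundle which appears in his statement is trivial over a disc.

\begin{thm}\label{tube}
Every continuous map $\bar\Delta\to X$ which is holomorphic in $\Delta$ lies in
some tube.
\end{thm}

Let $\calH$ be the Hilbert space of holomorphic maps $h:\Delta\to\cc^n$ such that
$h'$ belongs to the Hardy space $H^2$. It embeds continuously in
$C^0(\bar\Delta,\cc^n)$. Fix a tube and a point $w_0$ with $\Psi(0,w_0)=x_0$. Let
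$\calO$ be the set of $h\in\calH$ such that $h(0)=w_0$ and the graph of $h$ over
$\bar\Delta$ is contained in $W$. It is open in the affine subspace
$\{h(0)=w_0\}$.

For $h\in\calO$ the dilations $h(rz)$ converge to $h$ in $\calH$ as $r\nearrow1$.
So the elements of $\calO$ which correspond to discs are dense in $\calO$.

On $W$ put
\[
\chi=\log\big|\partial_{w_1}\Psi\wedge\dots\wedge\partial_{w_n}\Psi
\big|_\omega^2+u\circ\Psi .
\]
Then $\ddb\chi=\Psi^*\Theta_u$. For a disc $f=\Psi(z,h(z))$ we have, using
\eqref{jensen},
\begin{equation}\label{chart}
\begin{split}
J&=\big|\partial_z\Psi(0,w_0)+\partial_w\Psi(0,w_0)h'(0)\big|_\omega^2,\\
N&=\int_{\partial\Delta}\chi(z,h)\,d\sigma-\chi(0,w_0),\\
E&=\int_{\partial\Delta}\big|\partial_z\Psi(z,h)+\partial_w\Psi(z,h)h'\big|^2
\,d\sigma .
\end{split}
\end{equation}
These formulas define $J$, $N$ and $E$ on the whole of $\calO$. The integrands
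are smooth in $(z,h)$ and at most quadratic in $h'$. Therefore all three
functionals are of class $C^2$ on $\calO$.

\subsection{The Laplacian}

Let $f=\Psi(z,g(z))$ be a disc with $g\in\calO$, and let $B$ be an adapted frame
along $f$. Define $v_j\in\calH$ by
\[
\partial_w\Psi(z,g(z))\,v_j(z)=V_j(z):=zB_j(z).
\]
Then $v_j(0)=0$, so $g+sv_j\in\calO$ for small $s\in\cc$. For a $C^2$ function
$\Phi$ on $\calO$ set
\[
\calL\Phi(f)=\sum_{j=1}^n\frac{\partial^2}{\partial s\,\partial\bar s}
\Phi(g+sv_j)\Big|_{s=0}.
\]

\begin{lem}\label{laplace}
There is a constant $C_2$, independent of the disc, the frame and the tube, such
that
\[
\calL N=c,\qquad \calL J\ge n\,e^{-N/n},\qquad \calL E\le C_2(1+E).
\]
\end{lem}

\begin{proof}
By \eqref{chart}, $\calL N$ is the boundary integral of
$\sum_j\Theta_u(V_j,\bar V_j)$. Here $\Theta_u$ is regarded as a Hermitian form.
The vectors $V_j$ are $\gamma$-orthonormal on $\partial\Delta$, so this sum equals
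$\tr_\gamma\Theta_u=c$.

Let $f_s=\Psi(z,g+sv_j)$. Then $f_s'(0)=f'(0)+sB_j(0)$ in $T_{x_0}X$. Hence
$\calL J=\sum_j|B_j(0)|^2_\omega$, and Lemma \ref{center} applies.

Finally fix $z\in\partial\Delta$. The vector $f_s'(z)$ is a holomorphic section
of $T_X$ along the holomorphic curve $s\mapsto f_s(z)$. At $s=0$ we therefore
have
\[
\partial_s\partial_{\bar s}|f'_s|^2=|\nabla_sf_s'|^2-
R(V_j,\bar V_j,f',\bar f'),\qquad
\nabla_sf_s'=\nabla_zV_j+\operatorname{Tor}(V_j,f'),
\]
where $R$ and $\operatorname{Tor}$ are the curvature and the torsion of $\nabla$.
On $\partial\Delta$ we have $|V_j|=1$ and $|\nabla_zV_j|\le1+|\nabla_zB_j|$. Thus
\[
\partial_s\partial_{\bar s}|f'_s|^2\le
C\big(1+|\nabla_zB_j|^2+\lambda_f^2\big).
\]
Integrate over $\partial\Delta$ and use Lemma \ref{frame}.
\end{proof}

\subsection{Proof of Theorem \ref{degree}}

Fix $\ell>0$ and $\eps>0$. For $\tau\in[0,\ell]$ put
\[
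m(\tau)=e^{-c\tau/n},\qquad a(\tau)=\int_\tau^\ell m(t)\,dt,
\]
\[
\beta(\tau)=\int_0^\tau\big(c\,a(t)-(n+ct)\,m(t)\big)\,dt .
\]
Since $\int_0^\ell a(t)\,dt=\int_0^\ell t\,m(t)\,dt$, we have
$\beta(\ell)=-n\int_0^\ell m\,dt$. Consider
\[
F(\tau,f)=J(f)-a(\tau)N(f)+\beta(\tau)-\eps\,e^{-(C_2+1)\tau}\big(1+E(f)\big).
\]

\smallskip\noindent\emph{Step 1. A differential inequality.}
From $e^x\ge1+x$ we get
\[
n\,e^{-N/n}=n\,m\,e^{(c\tau-N)/n}\ge m\,(n+c\tau-N).
\]
Lemma \ref{laplace} and a direct differentiation give
\begin{align*}
\calL F&\ge m\,(n+c\tau-N)-c\,a-\eps\,C_2\,e^{-(C_2+1)\tau}(1+E),\\
\partial_\tau F&=mN+c\,a-(n+c\tau)\,m+\eps\,(C_2+1)\,e^{-(C_2+1)\tau}(1+E).
\end{align*}
Adding these, we find that at every disc
\begin{equation}\label{heat}
\partial_\tau F+\calL F\ \ge\ \eps\,e^{-(C_2+1)\ell}>0 .
\end{equation}

\smallskip\noindent\emph{Step 2. Existence of a maximum.}
Let $M$ be the supremum of $F$ over all $\tau\in[0,\ell]$ and all discs centered
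at $x_0$. By \eqref{bounds}, $M$ is finite, and $E(f_k)$ is bounded along a
maximizing sequence $(\tau_k,f_k)$.

Integrate the estimate of Lemma \ref{balayage} i) along paths which first go
inward by $|z-z'|$. This shows that the distance from $f_k(z)$ to $f_k(z')$ is at
most a constant times $|z-z'|^{1/2}$, uniformly in $k$ and in
$z,z'\in\bar\Delta$. After passing to a subsequence, $\tau_k\to\tau_*$ and $f_k$
converges uniformly on $\bar\Delta$ to a map $f_*$. This map is continuous on
$\bar\Delta$ and holomorphic in $\Delta$.

By Theorem \ref{tube}, $f_*$ lies in a tube $\Psi$. So do the $f_k$ for large
$k$. Write $f_k=\Psi(z,g_k)$ and $f_*=\Psi(z,g)$. Then $g_k\to g$ uniformly. The
matrix $\partial_w\Psi$ is uniformly invertible near the graph of $g$, so
\eqref{chart} shows that $\|g_k'\|_2$ is bounded. Hence $g\in\calO$, and
$g_k'\to g'$ weakly in $L^2(d\sigma)$.

Again by \eqref{chart}, we have $J(g_k)\to J(g)$, $N(g_k)\to N(g)$ and
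$E(g)\le\liminf E(g_k)$. Thus $F(\tau_*,g)\ge M$. On the other hand $F\le M$ on
$[0,\ell]\times\calO$, because discs are dense in $\calO$. So $(\tau_*,g)$ is a
maximum point of $F$ on $[0,\ell]\times\calO$.

\smallskip\noindent\emph{Step 3. The maximum is attained at $\tau_*=\ell$.}
Suppose $\tau_*<\ell$. Then $\partial_\tau F(\tau_*,g)\le0$, and the Hessian of
$F(\tau_*,\cdot)$ at $g$ is negative semidefinite on $\{v\in\calH:v(0)=0\}$.

Put $g^r(z)=g(rz)$. For $r$ close to $1$ the map $f^r=\Psi(z,g^r)$ is a disc.
Choose an adapted frame $B^r$ along it, and let $v_j^r$ be the corresponding
vectors. We claim that they stay bounded in $\calH$ as $r\nearrow1$.

Indeed, $|v_j^r|$ is uniformly bounded on $\partial\Delta$. In the coordinates of
the tube, the derivative of $v_j^r$ differs there from $\nabla_z(zB_j^r)$ by a
term $O(1+|(g^r)'|)$. Both this term and $E(f^r)^{1/2}$ are controlled by the
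norm of $g^r$ in $\calH$, which is bounded. So the claim follows from Lemma
\ref{frame}.

Since $F$ is of class $C^2$ and $g^r\to g$ in $\calH$, the Hessians at $g^r$
converge in norm to the Hessian at $g$. Therefore
\[
\limsup_{r\nearrow1}\ (\partial_\tau F+\calL F)(\tau_*,f^r)\le0 .
\]
This contradicts \eqref{heat}.

\smallskip\noindent\emph{Step 4. Conclusion.}
The constant disc at $\tau=0$ gives $M\ge-\eps$. Since $a(\ell)=0$ and
$J\le\kappa$ on $\calO$, Step 3 gives $M\le\kappa+\beta(\ell)$. Letting
$\eps\to0$ we obtain
\[
n\int_0^\ell e^{-ct/n}\,dt\le\kappa\qquad\text{for every }\ell>0 .
\]
Hence $c>0$. Letting $\ell\to\infty$ we get $n^2/c\le\kappa$. \qed

\section{Pluriclosed Forms and Positive Currents.}

\subsection{Proof of Theorem \ref{current}}

Let $\mathcal E$ be the Fr\'echet space of smooth real $(n-1,n-1)$-forms. Let
$\mathcal P\subset\mathcal E$ be the open cone of strictly positive forms, and
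let $\mathcal Z\subset\mathcal E$ be the subspace of pluriclosed forms, that is,
those with $\ddb S=0$. By Gauduchon's theorem \cite{Ga},
$\mathcal P\cap\mathcal Z\ne\varnothing$.

For $S\in\mathcal P\cap\mathcal Z$ consider the operator
$\varphi\mapsto\ddb\varphi\wedge S$. It is elliptic of index zero, and its formal
adjoint is $\rho\mapsto\ddb(\rho S)$. By the maximum principle its kernel
consists of the constants. Hence the kernel of the adjoint does too. Consequently
the range of each of these two operators consists of the top degree forms with
zero integral. The same is true for distributions.

By linear algebra, each $S\in\mathcal P$ can be written uniquely as
$S=\rho\,\gamma^{n-1}$, with $\gamma$ normalized and $\rho$ a smooth positive
function. Put $\delta=n/\kappa$ and
\[
q(S)=\delta\int_X\rho\,\omega^n .
\]
The function $q$ is continuous on $\mathcal P$. For every normalized $\eta$ the
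inequality of means gives $\eta\wedge\gamma^{n-1}\ge\omega^n$, with equality for
$\eta=\gamma$. So $q(S)=\delta\min_\eta\int_X\eta\wedge S$, and $q$ is concave.

\smallskip\noindent\emph{Step 1. If $S\in\mathcal P\cap\mathcal Z$, then
$\int_X\Theta\wedge S\ge q(S)$.}
Write $S=\rho\gamma^{n-1}$ and define $c$ by
\[
\int_X\Theta\wedge S=\frac cn\int_X\rho\,\omega^n .
\]
Then the equation
$\ddb u\wedge S=\frac cn\rho\,\omega^n-\Theta\wedge S$ has a smooth real
solution. This equation is \eqref{poisson}. Theorem \ref{degree} gives
$c/n\ge\delta$, as required.

\smallskip\noindent\emph{Step 2. Separation.}
In $\mathcal E\times\rr$ consider the sets
\[
\mathcal U=\{(S,t):S\in\mathcal P,\ t<q(S)\},\qquad
\Gamma=\Big\{\Big(S,\int_X\Theta\wedge S\Big):S\in\mathcal Z\Big\}.
\]
The first is open and convex, and the second is a linear subspace. They are
disjoint by Step 1. By the Hahn--Banach theorem there are a real $(1,1)$-current
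$T$ and a number $\alpha$ such that $\langle T,S\rangle-\alpha t$ vanishes on
$\Gamma$ and is positive on $\mathcal U$.

Take $S_0\in\mathcal P\cap\mathcal Z$ and $t<q(S_0)$. Then
$\alpha\big(\int_X\Theta\wedge S_0-t\big)>0$. The bracket is positive by Step 1,
so $\alpha>0$. We may assume that $\alpha=1$. Thus
\begin{equation}\label{sep}
\langle T-\Theta,S\rangle=0\ \text{ for }S\in\mathcal Z,\qquad
\langle T,S\rangle\ge q(S)\ \text{ for }S\in\mathcal P .
\end{equation}

\smallskip\noindent\emph{Step 3. The class of $T$.}
Since $\langle T-\Theta,S_0\rangle=0$, there is a real distribution $\varphi$
with $\ddb\varphi\wedge S_0=(T-\Theta)\wedge S_0$. The current
$T-\Theta-\ddb\varphi$ annihilates $\mathcal Z$ and all forms $\rho S_0$.

These forms span $\mathcal E$. Indeed, for $S\in\mathcal E$ we can solve
$\ddb(\rho S_0)=\ddb S$, and then $S-\rho S_0\in\mathcal Z$. Hence
$T=\Theta+\ddb\varphi$.

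\smallskip\noindent\emph{Step 4. The volume of $T$.}
By \eqref{sep} the current $T$ is positive. Testing it on the forms
$\rho\,\eta^{n-1}$ shows that $T\wedge\eta^{n-1}\ge\delta\,\omega^n$ as measures,
for every normalized $\eta$. So $T_{ac}\wedge\eta^{n-1}\ge\delta\,\omega^n$
almost everywhere.

Let $\eta$ run through a countable family whose values at each point are dense
among the normalized Hermitian forms at that point. The infimum of the left hand
side is then $(T_{ac}^n/\omega^n)^{1/n}\omega^n$. Therefore
$T_{ac}^n\ge\delta^n\omega^n$ almost everywhere. \qed

\subsection{Proof of Theorem \ref{main} and of the corollaries}

We use three known results.

\smallskip\noindent (A) (Popovici \cite[Theorem 1.3]{Po}; the K\"ahler case is due
to Boucksom \cite{Bo}.) Let $L$ be a line bundle on a compact complex manifold of
dimension $n$. Suppose that $L$ has a singular Hermitian metric whose curvature
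current $T\in2\pi c_1(L)$ is positive and satisfies $\int T_{ac}^n>0$. Then $L$
is big, and $\operatorname{vol}(L)\ge(2\pi)^{-n}\int T_{ac}^n$.

\smallskip\noindent (B) (Shokurov; Birkar, Cascini, Hacon and McKernan
\cite{BCHM}; see also \cite{VP}.) A Moishezon manifold without rational curves is
projective.

\smallskip\noindent (C) (The cone theorem, \cite[Theorem 3.7]{KM}.) If $(X,D)$ is
a projective klt pair and $K_X+D$ is not nef, then $X$ contains a rational curve.

\smallskip
Let $X$ be hyperbolic. The function $\varphi$ of Theorem \ref{current} is
quasi-plurisubharmonic, so it defines a singular metric on $K_X$ with curvature
$T$. By (A) the bundle $K_X$ is big, and its volume is at least the right hand
side of \eqref{volume}. In particular $X$ is Moishezon. A hyperbolic manifold
contains no rational curves, so $X$ is projective by (B).

By Kodaira's lemma, $K_X\sim_{\mathbb Q}A+D$, where $A$ is an ample and $D$ an
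effective $\mathbb Q$-divisor. For a small rational $\eps>0$ the pair
$(X,\eps D)$ is klt. By (C), $K_X+\eps D$ is nef. Hence
\[
(1+\eps)K_X\sim_{\mathbb Q}(K_X+\eps D)+\eps A
\]
is ample. The volume of $K_X$ is therefore $c_1(K_X)^n$, and \eqref{volume}
follows. Theorem \ref{main} is proved.

\smallskip
Corollary \ref{entire} follows from Theorem \ref{main} and Brody's theorem. Under
the assumption of Corollary \ref{hsc}, the Ahlfors--Schwarz lemma gives
$\kappa<\infty$, see \cite{Ko}. So Theorem \ref{main} applies, and the theorem of
Aubin and Yau provides the K\"ahler--Einstein metric. \qed

\section{Examples and Open Questions.}

\subsection{The role of hyperbolicity}

Hyperbolicity enters the proof of Theorem \ref{degree} in two places. The bound
$J\le\kappa$ determines the final constant. The bound \eqref{schwarz} gives the
estimates of Section 2, which keep the maximizing sequence from degenerating.
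Those estimates can fail as soon as there is an entire curve.

\begin{nnexmp}
Take $X=\pp^1\times\pp^1$ with the product of the Fubini--Study metrics, fix
$y\in\pp^1$, and let $f_\eps(z)=([z:\eps],y)$. On the boundary
$\lambda_{f_\eps}=O(\eps)$, while $\lambda_{f_\eps}(0)$ is of order $1/\eps$. So
$E(f_\eps)\to0$ although a whole sphere bubbles off. Lemmas \ref{key} and
\ref{balayage} both fail for this family.
\end{nnexmp}

\begin{nnrema}
The constants of Section 2 depend on $\gamma$, and we have no control over this
dependence. It does no harm, because they enter the definition of $F$ only
through the term multiplied by $\eps$. This is why the bound in Theorem
\ref{degree} is uniform in $\gamma$.
\end{nnrema}

\subsection{Open questions}

The present paper does not answer the following questions.

\begin{quest}
Let $Z$ be an irreducible compact hyperbolic complex \emph{space}. Is a
resolution of $Z$ always of general type?
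\end{quest}

A resolution may contain rational curves, so Lemma \ref{key} is not available
for it.

\begin{quest}
Does Corollary \ref{hsc} hold for Hermitian metrics whose holomorphic sectional
curvature is only quasi-negative?
\end{quest}

\begin{quest}
Can $n/\kappa$ be replaced by $(n+1)/\kappa$ in Theorem \ref{current}? If so,
does equality in the resulting volume bound characterize the ball quotients of
Example \ref{ball}?
\end{quest}

\end{document}
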